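\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=23mm, bottom=23mm, left=22mm, right=22mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{\varepsilon}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\bE{\mathbb{E}}
\def\Pb{\mathbb{P}}
\newcommand{\DISJ}{\mathrm{DISJ}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}

\title{Approximate Rank of Disjointness under Product Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under a product distribution, disjointness on $n$ elements can be decided with $O(\sqrt n)$ bits of communication, and this is tight. Its matrix has better low-rank approximations than such protocols provide. For polynomially small error, known methods give rank $2^{\tO(n^{1/3})}$. The same exponent $1/3$ underlies the fastest known algorithm for learning DNF formulas and the best known lower bound for depth-three bipartite formulas.

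We lower this exponent to $1-1/\sqrt2<0.293$. As a consequence, polynomial-size DNF formulas can be PAC learned under arbitrary distributions in time $2^{n^{0.293}}$, improving the 2001 bound of Klivans and Servedio. Also, depth-three bipartite formulas for the $m$-bit inner product function need size $m^{2+\sqrt2-o(1)}$, improving the cubic bound of Lokam.
\end{abstract}

\maketitle

\section{Introduction}

In two-party communication, Alice holds an input $A$, Bob holds an input $B$, and they want to evaluate a Boolean function $f(A,B)$. A protocol using $c$ bits splits the matrix of $f$ into at most $2^c$ rectangles, and so it computes a matrix of rank at most $2^c$. If the protocol errs with probability at most $\eps$ under some input distribution, then $f$ is within $L_1$-distance $\eps$ of this matrix. The least rank of a real matrix within $L_1$-distance $\eps$ of $f$ is the \emph{approximate rank} of $f$ under the distribution.

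We study this quantity for \emph{set disjointness}, defined for $A,B\subseteq[n]$ by
\[\DISJ_n(A,B)=1\quad\Longleftrightarrow\quad A\cap B=\varnothing.\]
For constant error and the worst input distribution, the logarithm of the approximate rank is $\sqrt n$ up to logarithmic factors, by a theorem of Razborov \cite{Raz03}. Our subject is \emph{product distributions}, in which $A$ and $B$ are independent. Babai, Frankl and Simon \cite{BFS86} showed that the communication complexity then drops to roughly $\sqrt n$. Bottesch, Gavinsky and Klauck \cite{BGK15} determined its order, and Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST26} recently gave a short proof of the bound $O(\sqrt{n\log(1/\eps)})$.

For rank one can do better than for protocols. With about $n/t$ bits the players can reduce to sets of size $t$, and for such sets there is an approximating polynomial of degree about $\sqrt t$. Balancing the two steps gives rank $2^{\tO(n^{1/3})}$, even for $\eps=1/\mathrm{poly}(n)$. Versions of this calculation appear in quantum communication \cite{BGK15}, in graph complexity \cite{Lok03}, in the learning of DNF formulas \cite{KS04}, and in the agnostic learning of disjunctions \cite{DKR25,CPS25}. The paper \cite{BGK15} also states a quantum bound of $\tO(n^{1/4})$ for constant $\eps$, but with a polynomial dependence on $1/\eps$. The applications below need polynomially small error, and in that regime we know of no earlier improvement on the exponent $1/3$.

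In this paper we obtain such an improvement. Throughout, we write
\[\alpha=1-\frac1{\sqrt2}=0.2928\ldots\]

\begin{theorem}\label{thm:main}
Fix $\gamma>0$. For every distribution $\mu$ on $2^{[n]}$ and every $\eps\in(0,1/2)$, there are
\[W=O\big(n^{\alpha+\gamma}(\log 1/\eps)^{1-\alpha}\big)\]
and families $\cF_1,\dots,\cF_r\subseteq 2^{[n]}$ with $r\le e^W$ such that the following holds. For every $B\subseteq[n]$ there are real numbers $c_1(B),\dots,c_r(B)$ with $\sum_i|c_i(B)|\le e^W$ and
\[\bE_{A\sim\mu}\Big|\DISJ_n(A,B)-\sum_{i=1}^r c_i(B)\one_{\cF_i}(A)\Big|\le\eps .\]
In particular, $\DISJ_n$ has approximate rank at most $e^W$ under every product distribution.
\end{theorem}

The main part of the proof is algorithmic, and this lets us address a question going back to Valiant \cite{Val84}: how fast can one learn a DNF formula from random labelled examples, drawn from an unknown and arbitrary distribution? For formulas of polynomial size, Bshouty \cite{Bsh96} achieved time $2^{\tO(\sqrt n)}$, and in 2001 Klivans and Servedio \cite{KS04} achieved time $2^{\tO(n^{1/3})}$. Razborov and Sherstov \cite{RS10} proved that no algorithm based on halfspaces over a fixed set of features can improve the exponent. Our features depend on the data, and so this obstruction does not apply to them.

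\begin{theorem}\label{thm:dnf}
Fix $\gamma>0$. DNF formulas with at most $s\ge2$ terms on $n$ variables can be PAC learned under arbitrary distributions, with error $\eps$ and success probability $2/3$, in time
\[\mathrm{poly}(1/\eps)\cdot\exp\big(O(n^{\alpha+\gamma}\log s)\big).\]
\end{theorem}

The second application concerns the class $\Sigma_2^{cc}$ of \cite{BFS86}, in the language of graph complexity \cite{PRS88}. A \emph{bipartite formula} is an AND/OR formula of unbounded fan-in in which each leaf is an arbitrary function of Alice's input alone or of Bob's input alone. Its size is the number of leaves. For depth three and explicit functions of two $m$-bit strings, the best lower bound we know of is Lokam's $\Omega(m^3/\log^5m)$ \cite{Lok03}.

\begin{theorem}\label{thm:formula}
Every depth-three bipartite formula for the inner product modulo $2$ of two $m$-bit strings has size at least $m^{2+\sqrt2-o(1)}$.
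\end{theorem}

We do not claim that $\alpha$ is optimal. The exponent $o(1)$ in Theorem~\ref{thm:main} would make the bound of Theorem~\ref{thm:formula} superpolynomial, and we have not been able to prove this.

The core of the proof is the case $|B|\le t$, where we replace $\sqrt t$ by $t^{\sqrt2-1+o(1)}$. Given a parameter $z$, we spend about $t/z$ bits on splitting $\mu$ into pieces in which conditioning on $d$ elements changes the probabilities of only about $zd$ elements of $B$. In such a piece, either $A$ almost always meets $B$, or the expected size of $A\cap B$ is at most about $z$. An approximating polynomial for AND then reduces the problem to subsets of $B$ for which this expectation is about $\sqrt z$. For these we use inclusion--exclusion to depth about $\sqrt z$, postponing the elements whose probabilities have changed. The postponed elements form a new instance of size about $z$, to which we apply the same argument.

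Several of the ingredients adapt known ideas. The decomposition is an increment argument, related to correlation rounding \cite{RT12} and to density-restoring partitions \cite{GPW17}. The weights in Lemma~\ref{lem:good} are updated as in Littlestone's Winnow algorithm \cite{Lit88}. The reductions to small sets in the last two sections come from \cite{BFS86,HMST26} and from \cite{Bsh96}, respectively.

\medskip\noindent
\textbf{Paper organization.} Section~\ref{sec:pieces} contains the decomposition. In Section~\ref{sec:small} we use it to approximate disjointness from small sets. Theorems~\ref{thm:main} and~\ref{thm:formula} are deduced in Section~\ref{sec:rank}, and Theorem~\ref{thm:dnf} in Section~\ref{sec:dnf}.

\section{Distributions with few exceptional elements}\label{sec:pieces}

Logarithms are natural, $n$ is sufficiently large, and $\ell=\log n$. The notation $\tO$ hides a fixed power of $\ell$. For $b\in\mathbb R^n$ and $T\subseteq[n]$ we write $b(T)=\sum_{j\in T}b_j$. We abbreviate $\DISJ_n(A,B)$ to $D_B(A)$.

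Let $\mu$ be a distribution on $2^{[n]}$. In algorithmic statements it is given as a list of sets with rational weights. We describe families $Y\subseteq2^{[n]}$ by Boolean circuits whose inputs are the indicators of $j\in A$. A construction has \emph{cost} $W$ if all the families it produces are gates of one circuit with at most $e^W$ gates, and its running time is polynomial in $e^W$ and the length of the description of $\mu$.

If $\mu(Y)>0$, let $\mu_Y$ be $\mu$ conditioned on $Y$, and put
\[a_j(Y)=\frac1n+\Pb_{A\sim\mu_Y}[j\in A]\in[1/n,2].\]
A \emph{$d$-subcube} is a family obtained by prescribing, for at most $d$ elements, whether they belong to $A$. There are at most $(2n+1)^d\le n^{2d}$ of them. A \emph{$d$-test} in $Y$ is an intersection $E$ of $Y$ with a $d$-subcube such that $\mu_Y(E)\ge n^{-d}$.

A \emph{piece} is a pair $(Y,u)$, where $\mu(Y)>0$ and $u\in[1/n,2]^n$. The \emph{exceptional elements} of a test $E$ in this piece are those of
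\[\Exc(E)=\{j\in[n]: a_j(E)\notin[u_j/2,\,2u_j]\}.\]
For the rest of the section, fix positive integers $z,t,p$ with $zp\le t\le n$. Given positive weights $b\in\mathbb R^n$, call a piece \emph{$b$-regular} if $b(\Exc(E))\le zd$ for every $d\ge1$ and every $d$-test $E$ in it.

\begin{lemma}\label{lem:regular}
If $b([n])\le4t\ell$, then at cost $\tO(t/z)$ one can construct pairwise disjoint $b$-regular pieces which cover all but $n^{-p}$ of the measure $\mu$.
\end{lemma}

\begin{proof}
The idea is that if many violating tests can be removed from a family, then one of the resulting parts has a larger potential. Put $\lambda=30\ell/z$ and
\[\Lambda(Y)=\log\mu(Y)-\lambda\sum_jb_j\log a_j(Y).\]
The second term ranges over an interval of length at most $R=4\lambda t\ell\log(2n)=\tO(t/z)$. We first show that every family $Y_0$ of positive measure contains a regular piece of measure at least $e^{-R}\mu(Y_0)/2$.

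Start with $Y=Y_0$ and perform the following pass. Set $u_j=a_j(Y)$ and $Z=Y$. As long as $\mu(Z)\ge\mu(Y)/2$ and $(Z,u)$ is not $b$-regular, remove from $Z$ a $d$-test $E$ with $b(\Exc(E))>zd$, for some $d$. If the pass ends with $\mu(Z)\ge\mu(Y)/2$, output $(Z,u)$.

Otherwise, let $E_1,\dots,E_r$ be the removed tests, with parameters $d_1,\dots,d_r$. Let $E_0$ be the remainder, which we omit if it has measure zero. Writing $q_i=\mu_Y(E_i)$, we have $q_i\ge n^{-d_i}/2$ for $i\ge1$, and $\sum_{i\ge1}q_i>1/2$. The function $\varphi(x)=x-1-\log x$ is nonnegative, and it exceeds $1/6$ outside $[1/2,2]$. Since $\sum_{i\ge0}q_ia_j(E_i)=u_j$ for every $j$,
\begin{align*}
\sum_{i\ge0}q_i\big(\Lambda(E_i)-\Lambda(Y)\big)
&=\sum_{i\ge0}q_i\log q_i+\lambda\sum_{i\ge0}q_i\sum_jb_j\,\varphi\big(a_j(E_i)/u_j\big)\\
&\ge-\frac1e+\sum_{i\ge1}q_i\big(-d_i\ell-\log2+5d_i\ell\big)>1.2.
\end{align*}
So, evaluating $\Lambda$ to constant accuracy, we find a part $E_i$ with $\Lambda(E_i)\ge\Lambda(Y)+1$. Replace $Y$ by this part and begin a new pass. As $\mu(Y)\le\mu(Y_0)$, this happens at most $R$ times. As $\Lambda(Y)\ge\Lambda(Y_0)$, we always have $\mu(Y)\ge e^{-R}\mu(Y_0)$. Hence the output is a piece of the claimed measure.

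A violating test has $d<4t\ell/z$. So one can be found by exhaustive search, and a pass removes at most $2n^{4t\ell/z}$ of them. Finally, apply the procedure repeatedly to the uncovered part of $2^{[n]}$. After $\lceil2e^Rp\ell\rceil$ repetitions its measure is at most $n^{-p}$. The total cost is $\tO(t/z)$.
\end{proof}

We would like to take $b$ to be the indicator vector of $B$, but there are too many sets $B$ for that. The next lemma shows that a small collection of weight vectors serves all of them. Call a piece \emph{$B$-good} if
\[|B\cap\Exc(E)|\le4zd\quad\text{for every $d\ge p$ and every $d$-test $E$ in it.}\]

\begin{lemma}\label{lem:good}
There is a randomized construction of cost $\tO(t/z+p)$ which produces a list of collections of pairwise disjoint pieces. With probability at least $1-e^{-n^3/2}$, the following holds. For every $B$ with $|B|\le t$, the $B$-good pieces of one of the collections cover all but $2n^{-p}$ of the measure $\mu$.
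\end{lemma}

\begin{proof}
We grow a tree whose nodes carry a weight vector $b$ and a counter $\Delta$. At the root, $b_j=1/n$ for all $j$ and $\Delta=0$. At each node, apply Lemma~\ref{lem:regular} and add the resulting collection to the list. Then draw $n^{p+3}$ independent sets from $\mu$, and mark the pieces containing them. For every marked piece, every $d\ge p$ and every $d$-test $E$ in the piece, create a child by doubling the weights on $\Exc(E)$ and adding $d$ to the counter. We keep only the children with
\begin{equation}\label{eq:keep}
b([n])\le4t\ell\qquad\text{and}\qquad\Delta\le2t\ell/z.
\end{equation}
A node has at most $n^{p+3}n^{2d}\le n^{6d}$ children with a given $d$. Thus at most $2^\Delta n^{6\Delta}$ nodes have counter $\Delta$, and the tree has $\exp(\tO(t/z))$ nodes. This gives the bound on the cost.

Fix a node and a set $B$. If the pieces of this node which are not $B$-good have total measure more than $n^{-p}$, then one of them is marked with probability at least $1-e^{-n^3}$. By the union bound, this holds for all nodes and all $B$ with probability at least $1-e^{-n^3/2}$. Assume that it does.

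Let $|B|\le t$ and consider
\[\Phi(b)=b([n])-\sum_{j\in B}\log b_j.\]
Since $x/2>\log x$ for all $x>0$, we have $\Phi(b)\ge b([n])/2>0$. We walk down from the root, maintaining the inequality $\Phi(b)\le2t\ell-z\Delta$, which holds initially. If the collection at the current node is not as required, then some marked piece has a $d$-test $E$ with $d\ge p$ and $|B\cap\Exc(E)|>4zd$. By regularity, $b(\Exc(E))\le zd$. Hence doubling the weights on $\Exc(E)$ changes $\Phi$ by at most $zd-4zd\log2\le-zd$. The inequality is preserved, and it implies \eqref{eq:keep}, so the corresponding child is in the tree. As the tree is finite, the walk stops at a node whose collection is as required.
\end{proof}

\section{Disjointness from Small Sets}\label{sec:small}

Let $t,p$ be positive integers. A \emph{$(t,p)$-dictionary} for $\mu$ of cost $W$ is a circuit, constructed at cost $W$, with the following property. For every $B$ with $|B|\le t$, there is a linear combination $G$ of its gates, whose coefficients have absolute values summing to at most $e^W$, such that
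\[\bE_{A\sim\mu}|D_B(A)-G(A)|\le4n^{-p}.\]
The construction only has to find the circuit, not the coefficients. The aim of this section is the following theorem.

\begin{theorem}\label{thm:small}
Fix $\theta\in(\sqrt2-1,1]$. There is a randomized algorithm which, given $\mu$, $t$ and $p$, constructs a $(t,p)$-dictionary for $\mu$ of cost $\tO(t^\theta p^{1-\theta})$, with probability at least $1-e^{-n^2}$.
\end{theorem}

Until its proof, we keep the parameters $zp\le t\le n$ of Section~\ref{sec:pieces}. We first show that in a good piece, the expected size of the intersection is small unless disjointness is very unlikely.

\begin{lemma}\label{lem:mass}
If $(Y,u)$ is $B$-good and $\Pb_{A\sim\mu_Y}[A\cap B=\varnothing]\ge n^{-p}$, then $u(B)\le36zp\ell^2$.
\end{lemma}

\begin{proof}
Let $\eta\in[1/n,1/2]$, and start with $E=Y$. While some $j\in B$ has $\Pb_{A\sim\mu_E}[j\in A]\ge\eta$, delete from $E$ the sets containing $j$. No set disjoint from $B$ is deleted, so $\mu_Y(E)\ge n^{-p}$ throughout. Each step multiplies the measure by at most $e^{-\eta}$, so there are at most $p\ell/\eta$ steps. The final $E$ is therefore a $d$-test with $d=\lceil p\ell/\eta\rceil\le2p\ell/\eta$.

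Every $j\in B$ now has $a_j(E)<2\eta$. Thus every $j\in B$ with $u_j>4\eta$ is exceptional, and there are at most $4zd\le8zp\ell/\eta$ such elements. Substituting $x=4\eta$, we get
\[u(B)=\int_0^2|\{j\in B:u_j>x\}|\,dx\le\frac{4|B|}n+\int_{4/n}^2\frac{32zp\ell}x\,dx\le36zp\ell^2.\qedhere\]
\end{proof}

A small expected intersection does not by itself allow us to truncate inclusion--exclusion, because the elements may be strongly correlated. We get around this by never expanding in an element which is currently exceptional. Given a piece $(Y,u)$, write $Y_S=\{A\in Y:S\subseteq A\}$. For a positive integer $h$, call $S$ \emph{$h$-frequent} if $|S|<h$ and $\mu_Y(Y_S)\ge n^{-3h}$. In this case $Y_S$ is a $3h$-test. Note that $[n]$ has at most $n^{2h}$ subsets of size at most $h$.

\begin{lemma}\label{lem:expand}
Let $(Y,u)$ be a piece, and let $T_0\subseteq[n]$ satisfy $u(T_0)\le h/12$. There are a family $\cS$ of $h$-frequent sets, and sets $N_S\subseteq T_0\cap\Exc(Y_S)$ for $S\in\cS$, such that
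\[\bE_{\mu_Y}\Big|D_{T_0}-\sum_{S\in\cS}(-1)^{|S|}\one_{Y_S}D_{N_S}\Big|\le2^{-h}+n^{-h}.\]
\end{lemma}

\begin{proof}
We define a tree whose nodes are pairs $(S,T)$ of disjoint subsets of $T_0$, with root $(\varnothing,T_0)$. A node is \emph{terminal} if $S$ is not $h$-frequent. At a non-terminal node, put $N=T\cap\Exc(Y_S)$ and write $T\setminus N=\{j_1,\dots,j_r\}$. Its children are the pairs
\[(S_i,T_i)=\big(S\cup\{j_i\},\ N\cup\{j_1,\dots,j_{i-1}\}\big),\qquad 1\le i\le r.\]
By considering the first of $j_1,\dots,j_r$ which lies in $A$, we see that
\begin{equation}\label{eq:split}
\one_{Y_S}D_T=\one_{Y_S}D_N-\sum_{i=1}^r\one_{Y_{S_i}}D_{T_i}.
\end{equation}
In the subtree of the $i$-th child, every first coordinate contains $j_i$ and none of $j_{i+1},\dots,j_r$. Hence distinct nodes have distinct first coordinates. Let $\cS$ consist of the first coordinates of the non-terminal nodes, and let $N_S$ be the corresponding sets $N$. Iterating \eqref{eq:split} shows that the error in the lemma is at most the sum of $\mu_Y(Y_S)$ over the terminal nodes.

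The terminal nodes with $|S|<h$ contribute at most $n^{2h}n^{-3h}=n^{-h}$. Now suppose $|S|=h$. Each $j\in S$ was not exceptional when it was added, so at that moment its conditional probability was at most $2u_j$. Therefore $\mu_Y(Y_S)\le\prod_{j\in S}2u_j$, and these nodes contribute at most
\[\frac{(2u(T_0))^h}{h!}\le\Big(\frac{2e\,u(T_0)}h\Big)^h\le2^{-h}.\qedhere\]
\end{proof}

For the recursive step we need two standard facts. The first is a theorem of Buhrman, Cleve, de Wolf and Zalka \cite{BCWZ99}: for every $g\ge1$ and $\delta\in(0,1/2)$, some real multilinear polynomial of degree $O(\sqrt{g\log(1/\delta)})$ is within $\delta$ of $y_1y_2\cdots y_g$ at every point of $\{0,1\}^g$. The second is the Chernoff bound: if $X$ is a sum of independent random variables with values in $[0,1]$, then $\Pb[X\ge x]\le2^{-x}$ whenever $x\ge6\,\bE X$.

\begin{lemma}\label{lem:step}
There are $t'=\tO(zp)$ and $p'=\tO(p\sqrt z)$ with the following property. If $(t',p')$-dictionaries of cost $W'$ can be constructed for all distributions, then a $(t,p)$-dictionary for $\mu$ can be constructed at cost
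\[W'+\tO\big(t/z+p\sqrt z\big),\]
provided that one application of Lemma~\ref{lem:good} succeeds.
\end{lemma}

\begin{proof}
Put $g=zp\le n$. Choose an integer $k$ with $p\le k=O(p\sqrt{z\ell})$, and a polynomial
\[Q(y)=\sum_{I\subseteq[g],\ |I|\le k}c_I\prod_{i\in I}y_i\]
which is within $n^{-p}$ of $y_1\cdots y_g$ on $\{0,1\}^g$. There are at most $n^{2k}$ sets $I$. Since $|Q|\le2$ on the cube, M\"obius inversion gives $|c_I|\le2^{k+1}$, and so $\sum_I|c_I|\le n^{4k}$. Set
\[h=\lceil3000k\ell^2\rceil,\qquad t'=\lceil72h\ell k/p\rceil,\qquad p'=3h.\]
Then $t'=\tO(zp)$ and $p'=\tO(p\sqrt z)$.

\medskip\noindent
\textbf{The dictionary.} Apply Lemma~\ref{lem:good}. For every piece $(Y,u)$ that it produces and every $h$-frequent set $S$ of this piece, construct a $(t',p')$-dictionary for $\mu_{Y_S}$, and intersect each of its gates with $Y_S$. The union of all these circuits has cost $W'+\tO(t/z+h)$.

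\medskip\noindent
\textbf{Approximation on one piece.} Fix $B$ with $|B|\le t$, and a $B$-good piece $(Y,u)$. We find a combination $G_Y$ of gates, vanishing outside $Y$, with $\bE_{\mu_Y}|D_B-G_Y|\le2n^{-p}$. If $\bE_{\mu_Y}D_B<n^{-p}$, take $G_Y=0$. Otherwise Lemma~\ref{lem:mass} gives $u(B)\le36g\ell^2$.

Partition $B$ into $B_1,\dots,B_g$ by placing each element in a uniformly random part, independently. Write $B_I=\bigcup_{i\in I}B_i$. We claim that with positive probability, all $I$ with $|I|\le k$ and all $h$-frequent $S$ satisfy
\begin{equation}\label{eq:parts}
u(B_I)\le h/12\qquad\text{and}\qquad|B_I\cap\Exc(Y_S)|\le t'.
\end{equation}
Indeed, each element of $B$ lies in $B_I$ with probability at most $k/g$. So $u(B_I)/2$ is a sum of independent variables in $[0,1]$ with mean at most $18k\ell^2$, and the first inequality fails with probability at most $2^{-125k\ell^2}$. Since the piece is $B$-good, $|B\cap\Exc(Y_S)|\le12zh$. Hence $|B_I\cap\Exc(Y_S)|$ has mean at most $12hk/p$, and the second inequality fails with probability at most $2^{-t'}\le2^{-72h\ell}$. The claim follows by a union bound over the at most $n^{2k}$ sets $I$ and $n^{2h}$ sets $S$. Fix a partition satisfying \eqref{eq:parts}.

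Substituting $y_i=D_{B_i}(A)$ into $Q$ gives, for every $A$,
\begin{equation}\label{eq:outer}
\Big|D_B(A)-\sum_Ic_ID_{B_I}(A)\Big|\le n^{-p}.
\end{equation}
Expand each $D_{B_I}$ by Lemma~\ref{lem:expand}. By \eqref{eq:parts}, the lemma applies and all the resulting sets $N_S$ have size at most $t'$. We may therefore replace each $D_{N_S}$ by its approximation from the dictionary for $\mu_{Y_S}$. This gives a combination $G_I$ of gates, vanishing outside $Y$, with
\[\bE_{\mu_Y}|D_{B_I}-G_I|\le2^{-h}+n^{-h}+n^{2h}\cdot4n^{-3h}\le2^{1-h}.\]
Let $G_Y=\sum_Ic_IG_I$. By \eqref{eq:outer} and the choice of $h$,
\[\bE_{\mu_Y}|D_B-G_Y|\le n^{-p}+n^{4k}2^{1-h}\le2n^{-p}.\]
The absolute values of the coefficients of $G_Y$ sum to at most $n^{4k+2h}e^{W'}$.

\medskip\noindent
\textbf{Combining the pieces.} Choose the collection that Lemma~\ref{lem:good} provides for $B$, and let $G$ be the sum of $G_Y$ over its $B$-good pieces. These pieces are disjoint and cover all but $2n^{-p}$ of the measure, so $\bE_\mu|D_B-G|\le4n^{-p}$. There are $\exp(\tO(t/z+p))$ of them, so the coefficients of $G$ satisfy the required bound.
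\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume $t\le n$. The functions $D_B$ with $|B|\le t$ themselves form a dictionary of cost $O(t\ell)$. This proves the bound on the cost when $\theta=1$, and for every $\theta$ when $p\ge t$.

Suppose that the bound holds for some exponent $\sigma\in(0,1]$, and let $p<t$. Apply Lemma~\ref{lem:step} with $z=\lfloor(t/p)^{2/(3+\sigma)}\rfloor$, which satisfies $1\le z\le t/p$. The cost is
\[\tO\Big(\frac tz+p\sqrt z+(zp)^\sigma\big(p\sqrt z\big)^{1-\sigma}\Big)
=\tO\Big(\frac tz+pz^{(1+\sigma)/2}\Big)
=\tO\Big(p\,(t/p)^{\frac{1+\sigma}{3+\sigma}}\Big).\]
So the bound also holds for the exponent $(1+\sigma)/(3+\sigma)$. Starting from $1$, we obtain the exponents
\[1,\ \tfrac12,\ \tfrac37,\ \tfrac5{12},\ \dots,\]
which decrease to the positive root $\sqrt2-1$ of $\sigma^2+2\sigma=1$. After a number of steps depending only on $\theta$, the exponent is at most $\theta$.

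The whole construction has cost $\tO(n)$, so it uses Lemma~\ref{lem:good} at most $\exp(\tO(n))$ times. All these applications succeed with probability at least $1-e^{-n^2}$.
\end{proof}

\section{Approximate Rank for Product Distributions}\label{sec:rank}

To pass from small sets $B$ to arbitrary ones, we repeatedly condition on avoiding a large set. This step is not algorithmic.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\theta/(1+\theta)=\alpha$ at $\theta=\sqrt2-1$, we can fix $\theta\in(\sqrt2-1,1]$ with $\theta/(1+\theta)<\alpha+\gamma$. Choose a positive integer $p=O(\log 1/\eps)$ with $5n^{-p}\le\eps$, and put $t=\lceil(np^\theta)^{1/(1+\theta)}\rceil$.

Given a family $Y_0$ of positive measure, start with $Y=Y_0$ and $U=\varnothing$. While there is a set $B$ with $|B\setminus U|>t$ and $\bE_{\mu_Y}D_B\ge n^{-p}$, keep in $Y$ only the sets disjoint from $B$, and replace $U$ by $U\cup B$. There are at most $n/t$ steps, so at the end $\mu(Y)\ge n^{-pn/t}\mu(Y_0)$. Every member of $Y$ avoids $U$. Thus, for every $B$, either $\bE_{\mu_Y}D_B<n^{-p}$, or $D_B=D_{B\setminus U}$ on $Y$ and $|B\setminus U|\le t$.

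Repeating this on the uncovered part, we obtain $\exp(\tO(np/t+1))$ disjoint families $Y$ of this kind which cover all but $n^{-p}$ of the measure. For each of them take a $(t,p)$-dictionary for $\mu_Y$ from Theorem~\ref{thm:small}. (Its existence does not require the weights of $\mu$ to be rational.) Let $\cF_1,\dots,\cF_r$ be the intersections of each $Y$ with the gates of its dictionary.

Given $B$, approximate $D_B$ on each $Y$ by zero in the first case, and by the dictionary in the second. The total error is at most $5n^{-p}\le\eps$. Both $r$ and the sum of the absolute values of the coefficients are at most $e^W$, where
\[W=\tO\big(np/t+t^\theta p^{1-\theta}\big)=\tO\big(n^{\theta/(1+\theta)}p^{1/(1+\theta)}\big).\]
As $1/(1+\theta)\le1/\sqrt2=1-\alpha$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Consider a depth-three formula of size $L$. We may assume $L\le m^4$. After negating the function if necessary, the formula is an OR of at most $L$ ANDs, each of at most $L$ clauses of the form $f_j(x)\vee g_j(y)$. Let $H(x,y)=1$ where the formula is true, and $H(x,y)=-1$ elsewhere. Then $H$ is a $2^m\times2^m$ Hadamard matrix. For uniform $x,y$ and any functions $v,w$ bounded by $1$ in absolute value, we therefore have $|\bE H(x,y)v(x)w(y)|\le2^{-m/2}$.

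The formula is true with probability at least $1/4$, so one of its AND gates is true with probability at least $1/(4L)$. For this gate put $A(x)=\{j:f_j(x)=0\}$ and $B(y)=\{j:g_j(y)=0\}$, viewed as subsets of $[n]$ with $n=\max(L,m)$. The gate computes $\DISJ_n(A(x),B(y))$, and $H=1$ whenever it is true. Apply Theorem~\ref{thm:main} to the distribution of $A(x)$ with $\eps=1/(8L)$. We get
\[\frac1{8L}\le\sum_{i=1}^r\Big|\bE\,H(x,y)\,\one_{\cF_i}(A(x))\,c_i(B(y))\Big|\le e^{2W}2^{-m/2}.\]
Hence $m=O(W)=O(n^{\alpha+\gamma}\log n)$ for every fixed $\gamma>0$. This gives $n\ge m^{1/\alpha-o(1)}$, and so $n=L$ for large $m$. Since $1/\alpha=2+\sqrt2$, the theorem follows.
\end{proof}

\section{Learning DNF Formulas}\label{sec:dnf}

Identify a point of $\{0,1\}^n$ with the set $A$ of its false literals, in a ground set of size $2n$. Then the term with set of literals $B$ computes $D_B$. For learning, the reduction to small sets can be made algorithmic by the following form of a lemma of Bshouty \cite{Bsh96}.

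\begin{lemma}\label{lem:bshouty}
Let $f$ be a DNF formula with at most $s$ terms, let $P\subseteq\{0,1\}^n$ be nonempty, and let $t\ge1$. There is a subcube $C$, defined by at most $(2n/t)\log s+1$ literals, such that $P\cap C\ne\varnothing$ and $f$ agrees on $P\cap C$ with a DNF formula having at most $s$ terms, each with at most $t$ literals.
\end{lemma}

\begin{proof}
Call a term \emph{long} if it is true at some point of $P$ and more than $t$ of its literals are nonconstant on $P$. If there are long terms, then some literal which is nonconstant on $P$ occurs in at least a $t/(2n)$ fraction of them. Keep only the points of $P$ where this literal is false. Then $P$ stays nonempty, these terms cease to be long, and no new term becomes long. After at most $(2n/t)\log s+1$ steps, no long term remains. Now delete the terms which are false throughout $P$, and delete the literals which are constant on $P$ from the other terms.
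\end{proof}

We use two standard results. The first is boosting \cite{Fre95}. Suppose that for every distribution on a labelled sample of size $m$, we can find a $\pm1$-valued function having correlation at least $\kappa$ with the labels. Then $O(\kappa^{-2}\log m)$ such calls, with polynomial overhead, produce a majority vote of these functions which is correct on the entire sample. The second is Occam's razor \cite{BEHW87}. If $m\ge\eps^{-1}\log(10|\mathcal H|)$, then with probability at least $9/10$, every member of a finite class $\mathcal H$ which is correct on $m$ random examples has error at most $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
We may assume $\log s\le n$ and $\eps\ge2^{-n}$, since otherwise the stated time suffices to learn any Boolean function by memorizing examples. We may also assume $\gamma<1/2$. Fix $\theta$ as in the proof of Theorem~\ref{thm:main}, and put $t=\lceil n^{1/(1+\theta)}\rceil$. Choose a positive integer $p=O(\log s)$ with $4(2n)^{-p}\le1/(6s)$. The dictionaries of Theorem~\ref{thm:small} on $2n$ elements then have cost $W=\tO(n^{\theta/(1+\theta)}\log s)$.

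\medskip\noindent
\textbf{Short terms.} Suppose that a sample of size at most $m$ is labelled by a DNF formula $f$ with at most $s$ terms, each with at most $t$ literals. Write $\chi=2f-1$, and let $\mu$ be any distribution on the sample. If $\bE_\mu f\ge1/3$, then some term $D_B$ has $\bE_\mu[\chi D_B]=\bE_\mu D_B\ge1/(3s)$. Otherwise $|\bE_\mu[\chi D_\varnothing]|\ge1/3$.

In both cases the dictionary for $\mu$ provides a combination $G$ with $|\bE_\mu[\chi G]|\ge1/(6s)$. So one of its gates $F$ satisfies $|\bE_\mu[\chi F]|\ge\kappa$, where $\kappa=e^{-W}/(6s)$. Since $F$ is the average of $2F-1$ and $1$, one of the functions $\pm(2F-1)$, $\pm1$ has correlation at least $\kappa$ with $\chi$. We find it by trying all the gates. Boosting now gives a circuit of size $(se^W)^{O(1)}\log m$ which is correct on the sample, in time polynomial in $m$, $s$ and $e^W$.

\medskip\noindent
\textbf{Arbitrary terms.} Draw $m$ labelled examples, and let $P$ be the set of their points. Put $r=\lfloor(2n/t)\log s\rfloor+1$. We build a decision list greedily, as in \cite{Riv87,Bsh96}. For every subcube $C$ which meets $P$ and is defined by at most $r$ literals, run the procedure above on $P\cap C$ for the prescribed number of rounds. Then check whether its output is correct on $P\cap C$. By Lemma~\ref{lem:bshouty}, this succeeds for some $C$. Append the rule ``on $C$, use this circuit'' to the list, remove $C$ from $P$, and repeat until $P$ is empty.

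No subcube is used twice, so the list has at most $(2n+1)^r$ rules. It is correct on all the examples, and it is computed by a circuit of size at most $e^V\log m$, where
\[V=O(r\log n+W+\log s)=O(n^{\alpha+\gamma}\log s).\]
There are $\exp(e^{O(V)}\log^2m)$ circuits of this size. Hence Occam's razor applies with some $m=e^{O(V)}/\eps^2$, and the running time is $e^{O(V)}\mathrm{poly}(1/\eps)$.

Finally, the algorithm constructs $e^{O(V)}\log m=e^{o(n^2)}$ dictionaries, and each construction fails with probability at most $e^{-n^2}$. So the algorithm succeeds with probability at least $2/3$.
\end{proof}

\end{document}
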